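\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\renewcommand{\O}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\BdR}{B_{\dR}}
\newcommand{\Bcris}{B_{\mathrm{cris}}}
\newcommand{\Ainf}{\mathbb A_{\mathrm{inf}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Spa}{\mathrm{Spa}}
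\newcommand{\nrm}{\lVert\cdot\rVert}

\begin{document}

\title[Positivity of the $p$-adic Hodge metric]{Arithmetic Breuil-Kisin-Fargues modules in families and positivity of the $p$-adic Hodge metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth rigid space over a $p$-adic field. We show that de Rham $\Z_p$-local systems on $X$ are equivalent to locally free arithmetic Breuil-Kisin-Fargues modules over $X$. These modules define a canonical metric on the Griffiths line bundle. Our main result is the $p$-adic analogue of the curvature theorem of Griffiths: this metric is semipositive, for all primes and all weights, with no hypothesis on the reduction. It comes from a nef line bundle on a formal model, and it extends continuously across a boundary with unipotent monodromy. We deduce that Kato's heights of motives in a family over a projective base are exactly Arakelov heights, and we give an asymptotic formula for the number of members of bounded height in a pencil over $\Q$.
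\end{abstract}

\maketitle

\section{Introduction}

\subsection{Review of the work of Fargues, Du and Kato}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$. A theorem of Fargues identifies Breuil-Kisin-Fargues (BKF) modules $M$ with pairs $(T,\Xi)$, where $T$ is a finite free $\Z_p$-module and $\Xi$ is a $\BdR^+$-lattice in $T\otimes\BdR$. For a lattice $T$ in a de Rham representation one may take $\Xi=D_\dR(T)\otimes_K\BdR^+$. Du \cite{Du1} calls the resulting modules with Galois action \emph{arithmetic}. He characterizes them by the triviality of the $\Cp$-representation $M\otimes\Cp$, and shows that Wach modules, $(\varphi,\hat G)$-modules and prismatic $F$-crystals all give rise to them. So every de Rham lattice has a canonical integral de Rham realization $M/\xi M\subset D_\dR(T)\otimes_K\Cp$. Kato \cite{Ka}, following Koshikawa \cite{Ko}, uses it in place of the Hodge metric to define heights of motives.

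The complex Hodge metric is useful because of its behavior in families. For a variation of Hodge structure $E$, Griffiths \cite{Gr} proved that the line bundle
\[
\lambda=\bigotimes_i(\det\gr^iE)^{\otimes i}
\]
has semipositive curvature, and Schmid \cite{Schmid} described the metric at the boundary. We prove $p$-adic counterparts of these theorems.

\subsection{Arithmetic Breuil-Kisin-Fargues modules in families}
Let $X$ be a smooth rigid space over $K$.

\begin{defn}\label{def-intro}
A \emph{BKF module over $X$} is a finite locally free $\Ainf$-module $\MM$ on the pro-\'etale site of $X$ with an isomorphism $(\varphi^*\MM)[1/\varphi(\xi)]\simeq\MM[1/\varphi(\xi)]$. It is \emph{arithmetic} if its fiber at every classical point is arithmetic.
\end{defn}

\begin{thm}[Theorem~\ref{equivalence}]\label{intro-equiv}
The \'etale realization is an equivalence between arithmetic BKF modules over $X$ and de Rham $\Z_p$-local systems on $X$.
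\end{thm}

\begin{rem}
A relative theory was anticipated in \cite[Remark 1.11]{Du1}. The point of the theorem is local freeness. Pappas-Rapoport \cite{PR} attach to a de Rham local system a shtuka, which is not defined at the crystalline end of $\Spa(\Ainf)$. On a fixed smooth model, crystalline local systems give prismatic $F$-crystals that are in general locally free only on the analytic locus \cite{DLMS,GR}. Our proof uses the local relative $p$-adic monodromy theorem, proved recently by Du \cite{Du2}, and by Diao-Moon-Yao \cite{DMY} for curves.
\end{rem}

\subsection{Positivity of the Hodge metric}
Let $\LL$ be a de Rham $\Z_p$-local system and $E=D_\dR(\LL)$. At each point of the Berkovich space of $X$, the Nygaard filtration of the BKF module gives a lattice in each $\Fil^iE$, hence a norm on $\lambda$ (Definition~\ref{hodgenorm}). We call this the \emph{Hodge metric}. Our main result is the following.

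\begin{thm}[Theorem~\ref{main}]\label{intro-main}
The Hodge metric is piecewise linear and semipositive. Thus, if $X$ is quasi-compact and separated, a power of the metrized bundle $\lambda$ comes from a line bundle $\cL$ on a formal model $\fX$, and $\deg_Z\cL\geq0$ for every proper curve $Z\subset\fX_k$. When $k$ is finite, $\deg_Z\cL=0$ if and only if the $F$-crystal of $\LL$ along $Z$ is constant.
\end{thm}

\begin{thm}[Theorem~\ref{boundary}]\label{intro-boundary}
Let $D\subset X$ be a normal crossings divisor, and let $\LL$ be a de Rham $\Z_p$-local system on $X\setminus D$ with unipotent geometric monodromy along $D$. Then the Hodge metric extends continuously to the canonical extension of $\lambda$, and is there a uniform limit of semipositive piecewise linear metrics.
\end{thm}

The idea for Theorem~\ref{intro-boundary} is that a BKF module is obtained from a trivial module by modifications along the infinitely many divisors $\varphi^{-n}(\xi)$. Stopping after $m$ steps gives a piecewise linear metric $\nrm_m$. We show that the geometric means of these metrics with weights $p^m$ are semipositive, since their degrees telescope to the degree of a quotient of a trivial module over Witt vectors.

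\begin{rem}\quad
\begin{enumerate}
\item For abelian schemes the Hodge metric is the Faltings metric, whose positivity is classical \cite{MB}. In characteristic $p$, Goldring \cite{Go} proved that the Griffiths bundle of a $G$-zip is nef, under a condition relating $p$ and the cocharacter.
\item Pila-Shankar-Tsimerman \cite{PST} use a different norm, defined by the Hodge-Tate comparison. In \cite{CM} a norm of this kind is compared with a continuous metric up to a bounded factor.
\item The determinant of a torsion module over Witt vectors, and its positivity, come from the work of Zhu \cite{Zhu} and Bhatt-Scholze \cite{BS} on the affine Grassmannian. We need only an elementary case, which we prove in Lemma~\ref{degree}.
\item Theorem~\ref{intro-boundary}, which allows $D=\emptyset$, and Theorem~\ref{intro-count} below do not use \cite{Du2}. We do not know whether the metric remains piecewise linear along $D$.
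\end{enumerate}
\end{rem}

\subsection{Heights of motives}
Let $Y\to S$ be a smooth projective family over a number field, and let $M_s=H^w(Y_s)$. Koshikawa \cite{Ko} proved, under certain hypotheses, that finitely many rational points $s$ give motives of bounded height. Our results identify the height function exactly.

\begin{thm}[Theorem~\ref{heights}]
If $S$ is smooth and projective, Kato's height $h_\star(M_s)$ is the height of $s$ with respect to a hermitian $\Q$-line bundle on a projective integral model of $S$. The same holds for the height defined by the Hodge metrics, and in that case the bundle is semipositive at every place.
\end{thm}

Kato asks how many motives have bounded height \cite[\S 0.4]{Ka}. For elliptic curves and the Faltings height, see \cite{Ho}. We answer the question inside any pencil.

\begin{thm}[Theorem~\ref{count}]\label{intro-count}
Suppose that $S$ is open in $\mathbb P^1_\Q$ and the period map is not constant. Let $\delta>0$ be the degree of the Griffiths bundle. Then, for some $c>0$,
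\[
\#\{s\in S(\Q): H_\star(M_s)\leq B\}\sim c\,B^{2/\delta}\qquad(B\to\infty).
\]
\end{thm}

\subsection{Structure of the paper}
In \S\ref{sec2} we define the Hodge norm of a BKF module and its approximations. In \S\ref{sec3} we prove Theorem~\ref{intro-equiv}. Positivity is proved in \S\ref{sec4} and applied to heights in \S\ref{sec5}.

\subsection{Notions and conventions}
We write $\Cp$ for the completion of $\overline K$, with $|p|=p^{-1}$, and $C$ for a complete algebraically closed extension of $\Cp$. Perfectoid Huber pairs $(R,R^+)$ are over $(\Cp,\O_{\Cp})$. We put $A=A(R^+)=W(R^{\flat+})$, with Fontaine's surjection $\theta:A\to R^+$. Fix $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and let
\[
\mu=[\epsilon]-1,\qquad \mu_n=\varphi^{-n}(\mu),\qquad \xi=\mu/\mu_1,\qquad t=\log[\epsilon].
\]
Then $\ker\theta=\xi A$ and $\theta(\mu_n)=\zeta_{p^n}-1$. The lattices we define do not depend on $\epsilon$. The cyclotomic character has weight $-1$. Rigid spaces are adic spaces, and metrics are defined on their rank one points. We always argue on one connected component at a time.

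\section{Breuil-Kisin-Fargues modules and their Hodge norms}\label{sec2}

This section describes a BKF module as a limit of elementary modifications, each of which behaves well in families.

\subsection{Elementary modifications}
\begin{defn}
A \emph{pair} over $R$ is a finite free $\Z_p$-module $T$ with a $\BdR^+(R)$-submodule $\Xi\subset T\otimes\BdR(R)$ which has a basis $\xi^{a_1}e_1,\dots,\xi^{a_r}e_r$, for some basis $(e_j)$ of $T_B:=T\otimes\BdR^+(R)$. The $a_j$ are the \emph{weights}. Put $E=\Xi/\xi\Xi$, and let $\Fil^iE$ be the image of $\Xi\cap\xi^iT_B$. It is free over $R$ of rank $d_i=\#\{j:a_j\geq i\}$. We put $d=\sum_ja_j$.
\end{defn}

Suppose the weights lie in $[0,b]$. For $0\leq m\leq\infty$ and $0\leq i\leq b$, define
\[
N_m=\{x\in T\otimes A:\varphi^n(x)\in\Xi\text{ for all integers }1\leq n\leq m\},\qquad P_{m,i}=N_m\cap\xi^{-i}\Xi .
\]
Let $\pi_i:P_{m,i}\to\Fil^iE$ send $x$ to the class of $\xi^ix$, and let $\Lambda^i_m$ be its image. By definition,
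\begin{equation}\label{relations}
N_0=T\otimes A,\qquad P_{m,b}=N_m,\qquad P_{m,i-1}=\ker\pi_i\ \ (i\geq1),\qquad P_{m,0}=\varphi(N_{m+1}).
\end{equation}
The $R^+$-module $\Lambda^i_m$ generates $\Fil^iE$ over $R$. Indeed $T_B/\xi^{b+1}=T\otimes A[1/p]/\xi^{b+1}$, so up to a power of $p$ every element of $\Fil^iE$ is the class of $\xi^ix$ with $x\in(T\otimes A)\cap\xi^{-i}\Xi$. Then $\mu_1^bx\in P_{\infty,i}$, and $\theta(\mu_1)$ is a unit of $R$.

\begin{lem}\label{elementary}
Let $P$ be a free $A$-module of rank $r$, let $V$ be a free $R$-module of rank $e$, and let $\pi:P\to V$ be an $A$-linear map whose image generates $V$. Locally on $\Spa(R,R^+)$, there is a basis $x_1,\dots,x_r$ of $P$ such that $\pi(x_1),\dots,\pi(x_e)$ is a basis of $V$ and $\pi(x_j)=0$ for $j>e$. The image of $\pi$ is then free over $R^+$, the kernel has the basis $\xi x_1,\dots,\xi x_e,x_{e+1},\dots,x_r$, and both commute with base change to any perfectoid Huber pair.
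\end{lem}

\begin{proof}
The $e\times e$ minors of $\pi$ generate the unit ideal. On the rational subset where the first minor has the largest absolute value, Cramer's rule writes each $\pi(x_j)$ as an $R^+$-linear combination of $\pi(x_1),\dots,\pi(x_e)$. For $j>e$, lift the coefficients along $\theta$ and subtract. The last sentence is clear in this basis.
\end{proof}

Induction along \eqref{relations} gives the following.

\begin{cor}\label{finitefree}
Let $m<\infty$. Locally on $\Spa(R,R^+)$, the modules $P_{m,i}$ and $\Lambda^i_m$ are finite free over $A$ and $R^+$ and commute with base change, and each inclusion $P_{m,i-1}\subset P_{m,i}$ has matrix $\mathrm{diag}(\xi,\dots,\xi,1,\dots,1)$ in suitable bases. If $N_\infty$ is finite free, the same holds for the formation of $P_{\infty,i}$ and $\Lambda^i_\infty$ from $N_\infty$.
\end{cor}

\subsection{The Hodge norm}
A \emph{BKF module over $A$} is a finite free module $M$ with an isomorphism $(\varphi^*M)[1/\varphi(\xi)]\simeq M[1/\varphi(\xi)]$. In the rest of this section $(R,R^+)=(C,\O_C)$.

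\begin{thm}[Fargues, {\cite[Lemma 4.26, Theorem 4.28]{BMS}}]
For a BKF module $M$, put $T=(M\otimes W(C^\flat))^{\varphi=1}$ and $\Xi=M\otimes\BdR^+$. Then $M[1/\mu]=T\otimes A[1/\mu]$, and $M\mapsto(T,\Xi)$ is an equivalence between BKF modules and pairs over $C$.
\end{thm}

The inverse functor has the following well-known description.

\begin{lem}\label{formula}
We have $M=\{x\in T\otimes A[1/\mu]:\varphi^n(x)\in\Xi\text{ for all }n\geq0\}$.
\end{lem}

\begin{proof}
The modules $\varphi^n(M)$ and $M$ agree after inverting $\varphi(\xi)\cdots\varphi^n(\xi)$, a unit of $\BdR^+$. So $\varphi^n$ takes a basis of $M$ to a basis of $\Xi$. It therefore suffices to show that $a\in A[1/\mu]$ lies in $A$ if $\varphi^n(a)\in\BdR^+$ for all $n\geq0$. Write $a=a'/\mu^s$ with $a'\in A$ and $s\geq1$. Then $a'\in\bigcap_n\ker(\theta\varphi^n)$, and this ideal is $\mu A$ by \cite[Lemma 3.23]{BMS}. Conclude by induction on $s$.
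\end{proof}

The pair $(T,\xi^aT_B)$ corresponds to $\mu^aT\otimes A$. Hence, if the weights lie in $[a,b]$,
\begin{equation}\label{bounds}
\mu^bT\otimes A\subset M\subset\mu^aT\otimes A,\qquad\det M=\mu^d\det T\otimes A.
\end{equation}
For weights in $[0,b]$ we get $M=P_{\infty,0}$ and $\varphi^{-1}(M)=N_\infty$.

\begin{defn}\label{hodgenorm}
For $i\in\Z$, let $\Lambda^i\subset\Fil^iE$ be the image of the Nygaard submodule $\{x\in M:\varphi(x)\in\varphi(\xi)^iM\}$. The \emph{Hodge norm} on $\det\gr^iE$ has unit ball $\det\Lambda^i\otimes(\det\Lambda^{i+1})^{-1}$. We write $\nrm$ for the induced norm on $\lambda=\bigotimes_i(\det\gr^iE)^{\otimes i}$. The \emph{Kato norms} are defined in the same way from the lattices $(M/\xi M)\cap\Fil^iE$.
\end{defn}

A twist by $\Z_p(-1)$ replaces $M$ by $\mu M$. It shifts the index of $\Lambda^i$ by one and replaces $\lambda$ isometrically by $\lambda\otimes\det E$. For weights in $[0,b]$ and $0\leq i\leq b$, the Nygaard submodule is $M\cap\xi^iN_\infty=\xi^iP_{\infty,i}$. So $\Lambda^i=\Lambda^i_\infty$, which is a lattice compatible with extension of $C$, and
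\[
\lambda=\bigotimes_{i=1}^b\det\Fil^iE\quad\text{has unit ball}\quad\bigotimes_{i=1}^b\det\Lambda^i .
\]
Let $\nrm_m$ be the norm on $\lambda$ with unit ball $\bigotimes_{i=1}^b\det\Lambda^i_m$.

\begin{lem}\label{approx}
For weights in $[0,b]$ and $m<\infty$, we have $(\zeta_{p^{m+1}}-1)^b\Lambda^i_m\subset\Lambda^i\subset\Lambda^i_m$. Consequently
\[
0\leq\log_p\frac{\nrm}{\nrm_m}\leq\frac{bd}{p^m(p-1)}.
\]
\end{lem}

\begin{proof}
For $n>m$ we have $\varphi^n(\mu_{m+1})\in\xi A$. As $\xi^bT_B\subset\Xi$, this gives $\mu_{m+1}^bN_m\subset N_\infty\subset N_m$. Intersect with $\xi^{-i}\Xi$, apply $\pi_i$, and use $\sum_{i\geq1}d_i=d$.
\end{proof}

Let $\kappa$ be the residue field of $C$. A bar denotes base change along $A\to W(\kappa)$, which sends $\xi$ to $p$.

\begin{lem}\label{saturated}
Suppose that the weights $a_j$ are nonnegative and that $\overline M/\varphi(\overline M)\simeq\bigoplus_jW(\kappa)/p^{a_j}$. Then the Hodge norms and the Kato norms agree.
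\end{lem}

\begin{proof}
Write $N=N_\infty$ and $P_i=P_{\infty,i}$. By Corollary~\ref{finitefree}, $\overline P_i/\overline M$ is a submodule of $\overline N/\overline M$ of length $d_1+\dots+d_i$, and it is killed by $p^i$. By hypothesis the $p^i$-torsion of $\overline N/\overline M$ has the same length, so $\overline P_i=\overline N\cap p^{-i}\overline M$. For $i\geq1$ it follows that the map
\[
\Lambda^i\otimes\kappa=\overline P_i/\overline P_{i-1}\xrightarrow{\ p^i\ }\overline M/p\overline M
\]
is injective. Hence $\Lambda^i$ is saturated in $M/\xi M$.
\end{proof}

\section{Arithmetic Breuil-Kisin-Fargues modules over a rigid space}\label{sec3}

We first recall the pair attached to a de Rham local system, allowing a boundary for use in \S\ref{sec4}. Then we prove Theorem~\ref{intro-equiv}.

\subsection{The pair of a de Rham local system}\label{setup}
Let $X$ be smooth over $K$, with a normal crossings divisor $D$. We use the pro-Kummer \'etale site \cite{DLLZ1}, which is the pro-\'etale site if $D=\emptyset$. A \emph{chart} is the perfectoid space $S=\Spa(R,R^+)$ of a log affinoid perfectoid object over $\Cp$. We need two standard properties.
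\begin{enumerate}
\item[(C1)] A chart $S$ is a limit of affinoids $S_j$ that are Kummer \'etale over $X$. The maps $S\to S_j$ are surjective, and $R^+$ is the completion of $\varinjlim\O(S_j)^\circ$. Hence $R^+=R^\circ$, and the spectral norm of $R$ is the supremum over the points lying above classical points.
\item[(C2)] If $C^+$ is a valuation ring, every map $\Spa(C,C^+)\to X$ lifts to some member of any covering by charts. Two lifts, to $S$ and $S'$, lift jointly to the product of $S$ and $S'$ in the site.
\end{enumerate}

Let $\LL$ be a de Rham $\Z_p$-local system on $X\setminus D$ with unipotent geometric monodromy along $D$. It extends to the Kummer \'etale site. There is a vector bundle $E$ on $X$, filtered by subbundles, with a logarithmic connection with nilpotent residues, and a filtered horizontal isomorphism
\[
E\otimes\O\mathbb B_{\dR,\log}\simeq\LL\otimes\O\mathbb B_{\dR,\log}.
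\]
See \cite[\S 7]{Sch} and \cite{LZ} for $D=\emptyset$, and \cite[Theorems 3.2.7, 3.2.12 and \S 3.4]{DLLZ2} in general. Put $\Xi=(E\otimes\O\mathbb B^+_{\dR,\log})^{\nabla=0}$. Locally $\O\mathbb B^+_{\dR,\log}$ is a power series ring over $\mathbb B_\dR^+$. Setting the variables equal to zero identifies $\Xi$ with $E\otimes\mathbb B^+_\dR$, and $\LL\otimes\mathbb B^+_\dR$ with $\sum_i\xi^{-i}\Fil^iE\otimes\mathbb B^+_\dR$.

So on a small chart we get a pair $(T,\Xi)$ over $R$, with $\Xi/\xi\Xi=E\otimes R$ as filtered modules. By (C2), its fiber over a geometric point of $X$ is well defined up to an isomorphism that is the identity on $E\otimes C$. Definition~\ref{hodgenorm} therefore gives Hodge metrics and Kato metrics on $\det\gr^iE$ and on $\lambda$.

\subsection{Rigidity}
For the rest of this section $D=\emptyset$.

\begin{lem}\label{unique}
Let $\LL$ be any $\Z_p$-local system on $X$, and let $\Xi'\subset\LL\otimes\mathbb B_\dR$ be a locally free $\mathbb B_\dR^+$-lattice. Suppose that at each classical point the $\Cp$-representation $\Xi'_x/\xi\Xi'_x$ is trivial. Then $\LL$ is de Rham and $\Xi'=\Xi$.
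\end{lem}

\begin{proof}
By \cite[Proposition 2.18]{Du1}, $\Xi'_x$ has a Galois invariant basis. So $\LL_x$ is de Rham and $\Xi'_x=D_\dR(\LL_x)\otimes\BdR^+$. Then $\LL$ is de Rham by \cite{LZ}, and the same reasoning gives $\Xi_x=\Xi'_x$.

On a small chart, suppose $\Xi'\subset\xi^{-a}\Xi$ with $a>0$. The map $\Xi'\to\xi^{-a}\Xi/\xi^{1-a}\Xi$ is given by a matrix over $R$ which vanishes above all classical points. It is zero by (C1). By induction $\Xi'\subset\Xi$, and by symmetry $\Xi'=\Xi$.
\end{proof}

\begin{lem}\label{relformula}
Let $\Spa(R,R^+)$ be a chart, and let $M$ be a BKF module over $A(R^+)$ with a $\varphi$-equivariant identification $M\otimes W(R^\flat)=T\otimes W(R^\flat)$. Then $M[1/\mu]=T\otimes A[1/\mu]$, and
\[
M=\{x\in T\otimes A[1/\mu]:\varphi^n(x)\in M\otimes\BdR^+(R)\text{ for all }n\geq0\}.
\]
\end{lem}

\begin{proof}
Since $R^+=R^\circ$, an element of $W(R^\flat)$ lies in $A$ if it does so at every rank one geometric point. Choose $a$ such that $\varphi(\xi)^a$ clears the denominators of the Frobenius matrix and of its inverse. At each point $\varphi^{-1}(M)$ spans $T_B$, so the weights lie in $[-a,a]$. By \eqref{bounds}, the matrix $G$ of a basis of $M$ in a basis of $T$ has $\mu^aG^{\pm1}$ integral at each point, hence over $A$. This proves the first assertion. In the second, the inclusion $\subset$ holds as in Lemma~\ref{formula}. For the other, apply Lemma~\ref{formula} at each point to the coordinates of $x$ in a basis of $M$.
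\end{proof}

\subsection{Local freeness}
We use the monodromy theorem in the following form. It is \cite[Theorem 1.4]{Du2}, combined with \cite{Ha} and \cite[Theorem 1.1]{GY} as explained in \cite[\S 1]{Du2}.

\begin{thm}[Du]\label{monodromy}
Let $\LL$ be a de Rham $\Z_p$-local system on $X$. Then $X$ has an \'etale covering by generic fibers of semistable formal schemes $\fX$, defined over finite extensions of $K$, on each of which $\LL$ is associated with a finite locally free logarithmic $F$-isocrystal $\mathcal F$.
\end{thm}

Association means the following. On a small chart, the value $\cM$ of $\mathcal F$ on $A_{\mathrm{cris}}(R^+)$ is a finite projective $\Bcris^+(R^+)$-module with $\varphi^*\cM\simeq\cM$, and there is a $\varphi$-equivariant isomorphism
\begin{equation}\label{assoc}
\cM[1/t]\simeq T\otimes\Bcris(R^+),
\end{equation}
functorial in the chart. Since $\mathcal F$ is a crystal, $\cM\otimes_\theta R$ is the pullback of the vector bundle $\mathcal F(\fX)$ on the generic fiber. So $\cM\otimes\BdR^+(R)=\Xi$ by Lemma~\ref{unique}.

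\begin{prop}\label{locallyfree}
Locally on such a chart, there is a BKF module $M$ over $A$ with a $\varphi$-equivariant identification $M[1/\mu]=T\otimes A[1/\mu]$ under which $M\otimes\BdR^+(R)=\Xi$.
\end{prop}

\begin{proof}
\emph{Step 1: the rings.} Let $\varpi=(p^\flat)^{3/2}$ and $z=[\varpi]/p$. Let $B_1^0$, $B_2^0$, $B_{12}^0$ be the completions of $A[z^{-1}]$, $A[z]$, $A[z^{\pm1}]$ for the ideal $I=(p,[\varpi])$. In each of them $I$ is principal, and we invert a generator to get $B_1$, $B_2$, $B_{12}$. As $(p,[\varpi])$ is a regular sequence in $A$, the three quotients by $I$ are the rings of polynomials over $R^{\flat+}/\varpi$ in $z^{-1}$, $z$ and $z^{\pm1}$. Hence $B_1,B_2\subset B_{12}$ and
\begin{equation}\label{sum}
B_{12}^0=B_1^0+B_2^0 .
\end{equation}
The adic spectra of $B_1$ and $B_2$ cover $\Spa(A)\setminus V(I)$. Theorems of Kedlaya (\cite{Ke}, \cite[Proposition 14.2.6]{SW}) give two facts. First, $B_1\cap B_2=A$. Second, if $R$ is a field and $R^+$ is a valuation ring, then every vector bundle on $\Spa(A)\setminus V(I)$ is trivial.

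\emph{Step 2: the bundle.} The reductions of $\xi$ and $\mu_1$ modulo $p$ are elements of $\O_{\Cp}^\flat$ of absolute value greater than $|\varpi|$. So $\mu=\xi\mu_1$ is a unit of $B_1$. For $n\geq1$, the element $\varphi^n(\xi)/p$ is a unit of $B_2^0$, being a unit multiple of $1-z[p^\flat]^{p^n-3/2}$. Hence $\varphi:A\to A$ extends to a map $\iota:\Bcris^+(R^+)\to B_2$, which commutes with $\varphi$. Moreover
\[
\iota(t)=p\mu\prod_{n\geq1}\frac{\varphi^n(\xi)}{p}\in\mu B_2^\times .
\]
Put $\cM_1=T\otimes B_1$ and $\cM_2=\cM\otimes_\iota B_2$. By \eqref{assoc} we have $\cM_2[1/\mu]=T\otimes B_2[1/\mu]$, so $\cM_1$ and $\cM_2$ agree over $B_{12}$. From $\varphi^*\cM\simeq\cM$ we get $\varphi^*\cM_2\simeq\cM_2$ and $\cM_2\otimes\BdR^+(R)=\Xi$. Here $B_2\to\BdR^+(R)$ is defined because $\theta(z)\in R^+$.

\emph{Step 3: a common basis.} Let $s$ be a point of the chart, of any rank, and form the same rings $B_*(s)$ from its completed residue field and valuation ring. For every $n$, the group $B_*(s)/I^nB_*^0(s)$ is the colimit of the corresponding groups over the rational neighborhoods of $s$. By Kedlaya's theorem, $\cM_1$ and $\cM_2$ have a common basis at $s$.

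For $j=1,2$, approximate this basis of $\cM_j$ and its dual basis over a neighborhood. After shrinking, their pairing matrix lies in $1+I\,\mathrm{Mat}_r(B_j^0)$, so we obtain a basis of $\cM_j$. If the approximations are close enough, we may shrink again so that the transition matrix $g$ between the two bases lies in $1+p\,\mathrm{Mat}_r(B_{12}^0)$.

If $g\equiv1\bmod p^n$, use \eqref{sum} to write $g=1+p^n(u_1+u_2)$ with $u_j\in\mathrm{Mat}_r(B_j^0)$. Then $(1+p^nu_1)^{-1}g(1+p^nu_2)^{-1}\equiv1\bmod p^{2n}$. Iterating gives $g=g_1g_2$ with $g_j\in\mathrm{GL}_r(B_j^0)$. Thus $\cM_1$ and $\cM_2$ have a common basis over a neighborhood of $s$.

\emph{Step 4: Frobenius.} Let $M$ be the $A$-span of this basis, and $G$ its matrix in a basis of $T$. The entries of $G^{\pm1}$ lie in $B_1\cap B_2[1/\mu]=A[1/\mu]$. The matrix $\Phi=G^{-1}\varphi(G)$ is invertible over $A[1/\varphi(\mu)]$, and also over $B_2$ because $\varphi^*\cM_2\simeq\cM_2$. As $\varphi(\mu)=\mu\varphi(\xi)$, for large $a$ the entries of $\varphi(\xi)^a\Phi^{\pm1}$ lie in $A[1/\mu]\cap B_2\subset B_1\cap B_2=A$. So $M$ is a BKF module, and it has the required properties by Step 2.
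\end{proof}

\begin{thm}\label{equivalence}
For a de Rham $\Z_p$-local system $\LL$ on $X$, the sheaf
\[
\MM(\LL)=\{x\in\LL\otimes\Ainf[1/\mu]:\varphi^n(x)\in\Xi\text{ for all }n\geq0\}
\]
is an arithmetic BKF module over $X$. The functor $\LL\mapsto\MM(\LL)$ is an equivalence onto the category of arithmetic BKF modules, with quasi-inverse $\MM\mapsto(\MM\otimes W(\widehat\O^\flat))^{\varphi=1}$.
\end{thm}

\begin{proof}
By Lemma~\ref{relformula}, applied on all smaller charts, $\MM(\LL)$ is locally the free sheaf on the module of Proposition~\ref{locallyfree}. So it is a BKF module with \'etale realization $\LL$. It is arithmetic because $\Xi/\xi\Xi$ is the pullback of $E$.

Conversely, let $\MM$ be arithmetic. Its \'etale realization $\LL$ is a $\Z_p$-local system with $\LL\otimes W(\widehat\O^\flat)=\MM\otimes W(\widehat\O^\flat)$, by \cite[Theorem 8.5.3]{KL}. By Lemma~\ref{relformula}, $\MM\otimes\mathbb B_\dR^+$ is a lattice in $\LL\otimes\mathbb B_\dR$. By Lemma~\ref{unique}, $\LL$ is de Rham and this lattice is $\Xi$. Then Lemma~\ref{relformula} gives $\MM=\MM(\LL)$. Both identifications are functorial.
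\end{proof}

\section{Positivity of the Hodge metric}\label{sec4}

We return to the setting of \S\ref{setup}. We show that our metrics come from formal models, and compute their degrees on curves in the special fiber.

\subsection{Piecewise linear metrics}
\begin{defn}
A metric on a line bundle $H$ over $X$ is \emph{piecewise linear} if, locally on the adic space $X$, some positive power of $H$ has a basis of norm one. On a quasi-compact separated open, a power of such a metric is induced by a line bundle $\cL$ on an admissible formal model $\fX$ \cite[\S 2]{GM}. The metric is \emph{semipositive} if $\deg_Z\cL\geq0$ for all such $(\fX,\cL)$ and all proper integral curves $Z\subset\fX_k$.
\end{defn}

On a proper variety, the uniform limits of these semipositive metrics are the semipositive metrics of Zhang \cite{Zh}.

\begin{lem}\label{descent}
Let $\Lambda$ be an invertible $\widehat\O^+$-submodule of $H\otimes\widehat\O$ which generates it. The metric on $H$ defined by $\Lambda$ is piecewise linear. If its $e$-th power is induced by $\cL$, then $\Lambda^{\otimes e}=\cL\otimes\widehat\O^+$.
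\end{lem}

\begin{proof}
We may assume $H$ has a basis $\sigma$. Let $x\in X$ be a point of any rank, and take a chart with a point above $x$ on which $\Lambda$ is free. There $\lVert\sigma\rVert=|u|$ with $u\in R^\times$. By (C1) we may take $u\in\O(S_j)^\times$. Let $y\in S_j$ lie over $x$. The value group of $x$ has finite index in that of $y$, so $|u(y)|^n=|g(y)|$ for some $n\geq1$ and $g\in\O_{X,x}^\times$. This equality holds on an open neighborhood of $y$. Kummer \'etale maps are open, so $\lVert\sigma\rVert^n=|g|$ near $x$.

On a small chart, generators of $\Lambda^{\otimes e}$ and $\cL$ differ by a unit of $R$ which has absolute value one at all rank one points. It is a unit of $R^\circ=R^+$.
\end{proof}

\subsection{Degrees of modules over Witt vectors}
Let $Z$ be a proper integral curve over $k$. Let $\kappa$ be an algebraic closure of $k(Z)$, and let $\cZ$ be the normalization of $Z$ in $\kappa$. It is a perfect scheme, and its local rings are the valuation rings of $\kappa$ containing $k$. It is the limit of normal curves $Z'$ finite over $Z$, with flat transition maps. So $\O_\cZ$ is coherent, and every finitely presented module comes from some $Z'$. Its \emph{degree} is the degree on $Z'$ divided by $[k(Z'):k(Z)]$.

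Put $\cW=W(\O_\cZ)$. Each $\cW/p^s$ is coherent, being a successive extension of copies of the coherent module $\O_\cZ$. For a finitely presented $\cW/p^s$-module $Q$, define
\[
\deg Q=\sum_{a=0}^{s-1}\deg(p^aQ/p^{a+1}Q).
\]

\begin{lem}\label{degree}\quad
\begin{enumerate}
\item The degree is additive in exact sequences, and $\deg\varphi^*Q=p\deg Q$.
\item Let $P$ be a finite locally free $\cW$-module. There is $c\geq0$ such that, for all $s$, every finitely presented quotient $Q$ of $P/p^sP$ has $\deg Q\geq-cs$. If $P$ is free, one may take $c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Any two finite filtrations of $Q$ by coherent submodules have refinements with the same graded pieces. So $\deg Q$ can be computed from any such filtration whose graded pieces are killed by $p$. This gives additivity. Frobenius multiplies the degree of an $\O_\cZ$-module by $p$.

(2) A globally generated coherent sheaf on a normal proper curve has nonnegative degree. Choose a line bundle $H$ of nonnegative degree such that $(P/pP)\otimes H$ is globally generated, with $H$ trivial if $P$ is free. Then every finitely presented quotient of $P/pP$ has degree at least $-c$, where $c=\operatorname{rank}(P)\deg H$. Each $p^aQ/p^{a+1}Q$ is such a quotient.
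\end{proof}

\subsection{Reduction along a curve}\label{reduction}
Let $\fX$ be a model of a quasi-compact separated open of $X$, and let $Z\subset\fX_k$ be a proper integral curve. There is a point $\mathrm{Spf}(\O_C)\to\fX$ centered at the generic point of $Z$, such that the residue field of $C$ is an algebraic closure $\kappa$ of $k(Z)$. To see this, choose a local function on $\fX$ which is not constant on $Z$. It defines a map to the formal affine line. Base change to the completed local ring of that line at the generic point of its special fiber. This gives an admissible formal scheme in which the generic point of $Z$ is closed, and closed points lift to finite extensions of the base.

For an affine open $U\subset\cZ$, let $C_U^+\subset\O_C$ be the preimage of $\O(U)\subset\kappa$. Then $\Spa(C,C_U^+)$ is homeomorphic to $U$, and it maps to $X$ because $U$ maps to $Z$. A bar now denotes base change along $A(C_U^+)\to\cW(U)$ or $C_U^+\to\O(U)$.

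Fix the pair $(T,\Xi)$ over $C$ attached to our point, and suppose its weights lie in $[0,b]$. For $m<\infty$, apply Corollary~\ref{finitefree} over the Huber pairs $(C,C_U^+)$ and reduce. By compatibility with base change the results glue to locally free $\cW$-modules $\overline P_{m,i}$ and vector bundles $\overline\Lambda{}^i_m$ on $\cZ$. Since $\xi$ reduces to $p$, the inclusions remain injective. Thus
\begin{equation}\label{reduced}
\overline P_{m,i}\subset T\otimes\cW,\qquad\overline P_{m,i}/\overline P_{m,i-1}=\overline\Lambda{}^i_m,\qquad\overline P_{m,0}=\varphi(\overline N_{m+1}).
\end{equation}
Put $\ell_m=\bigotimes_{i=1}^b\det\overline\Lambda{}^i_m$.

\begin{prop}\label{telescope}
For all $n\geq1$ we have $\sum_{m=0}^{n-1}p^m\deg\ell_m\geq0$.
\end{prop}

\begin{proof}
Let $\delta_m=\deg\big((T\otimes\cW)/\overline N_m\big)$, so that $\delta_0=0$. Computing the degree of $(T\otimes\cW)/\overline P_{m,0}$ in two ways by \eqref{reduced} gives $\delta_m+\deg\ell_m=p\delta_{m+1}$. The sum is therefore $p^n\delta_n$, which is nonnegative by Lemma~\ref{degree}(2).
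\end{proof}

\subsection{The curvature theorems}
\begin{thm}\label{boundary}
In the setting of \S\ref{setup}, the Hodge metric on $\lambda$ is a uniform limit of semipositive piecewise linear metrics on $X$. The Kato metrics on $\det\gr^iE$ are uniform limits of piecewise linear metrics. In particular all these metrics are continuous.
\end{thm}

\begin{proof}
By \eqref{bounds}, the metric on $\det E$ is defined by the $\widehat\O^+$-lattice generated by $\mu^d\det T$. So it is piecewise linear by Lemma~\ref{descent}. By the same lemma and (C2), the pullback to $\cZ$ of any model of it is generated by a power of $\mu^d\det T$. Hence the model has degree zero on every $Z$. After a Tate twist we may therefore assume that the weights lie in $[0,b]$.

For $m<\infty$, Corollary~\ref{finitefree} shows that the modules $\Lambda^i_m$ on small charts define locally free $\widehat\O^+$-modules. So $\nrm_m$ is piecewise linear, and so is
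\[
\nrm_{(n)}=\prod_{m=0}^{n-1}\nrm_m^{\,p^m/\sigma_n},\qquad\sigma_n=\frac{p^n-1}{p-1}.
\]
Lemma~\ref{approx} gives the uniform estimate
\[
0\leq\log_p\frac{\nrm}{\nrm_{(n)}}\leq\frac{nbd}{p^n-1}.
\]

Suppose that $(\fX,\cL)$ induces the $e\sigma_n$-th power of $\nrm_{(n)}$, and let $Z\subset\fX_k$ be a proper integral curve. Each point of $\cZ$ gives a valuation ring $C^+\subset\O_C$ and a map $\Spa(C,C^+)\to X$, which lifts to a small chart. By Lemma~\ref{descent}, Corollary~\ref{finitefree} and (C2), the lattice $\cL\otimes C^+$ equals $\bigotimes_{m<n}\bigotimes_{i\geq1}(\det\Lambda^i_m)^{\otimes ep^m}$, formed over $(C,C^+)$ from the fixed pair $(T,\Xi)$. Hence the pullback of $\cL$ to $\cZ$ is $\bigotimes_{m<n}\ell_m^{\otimes ep^m}$. Now $\deg_Z\cL\geq0$ by Proposition~\ref{telescope}.

Finally, $\Lambda^0_m$ induces a lattice in $\det\Fil^iE\subset\bigwedge^{d_i}E$. It is free on each rational subset where a given Pl\"ucker coordinate of $\Fil^iE$ is the largest, so it defines a piecewise linear metric. By Lemma~\ref{approx} with $i=0$, these metrics converge uniformly to the one induced by $\Lambda^0=M/\xi M$.
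\end{proof}

Now let $D=\emptyset$. Each map $\Spa(C,C_U^+)\to X$ lifts to a small chart locally on $U$, since \'etale coverings of this space split locally and finite \'etale coverings split. So we can pull back $\MM(\LL)$ and reduce it. The result is a locally free $\cW$-module $\overline M$ with an isomorphism $\varphi^*\overline M[1/p]\simeq\overline M[1/p]$. We call it the \emph{$F$-crystal of $\LL$ along $Z$}. It is \emph{constant} if it is the base change of an $F$-crystal over $\overline k$.

\begin{thm}\label{main}
Let $\LL$ be a de Rham $\Z_p$-local system on a smooth rigid space $X$ over $K$.
\begin{enumerate}
\item The Hodge metrics and the Kato metrics on $\det\gr^iE$ are piecewise linear.
\item The Hodge metric on $\lambda\otimes(\det E)^{\otimes a}$ is semipositive for every $a\in\Q$.
\item Suppose $k$ is finite, and let $(\fX,\cL)$ induce a positive power of the Hodge metric on $\lambda$. For a proper integral curve $Z\subset\fX_k$, we have $\deg_Z\cL=0$ if and only if $\overline M$ is constant.
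\end{enumerate}
\end{thm}

\begin{proof}
As in the previous proof, $\det E$ has degree zero on every $Z$. So we may assume that $a=0$ and that the weights lie in $[0,b]$.

(1) By Theorem~\ref{equivalence}, $N=\varphi^{-1}(\MM(\LL))$ is locally free. By Corollary~\ref{finitefree}, so are the sheaves $P_{\infty,i}$ and $\Lambda^i_\infty$, and the fibers of $\Lambda^i_\infty$ are the lattices $\Lambda^i$. Apply Lemma~\ref{descent}. For the Kato metrics use Pl\"ucker coordinates as before.

(2) Pull these sheaves back to $\cZ$ and reduce. We get a chain
\[
\overline N=\overline P_{\infty,b}\supset\dots\supset\overline P_{\infty,0}=\overline M=\varphi(\overline N)
\]
with quotients $\overline\Lambda{}^i$. By Lemma~\ref{descent}, $\deg_Z\cL$ is a positive multiple of $\gamma:=\deg(\overline N/\varphi(\overline N))$. The module $\overline N/\varphi^n(\overline N)$ is killed by $p^{bn}$, so Lemma~\ref{degree} gives
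\[
(1+p+\dots+p^{n-1})\gamma=\deg\big(\overline N/\varphi^n(\overline N)\big)\geq-cbn
\]
with $c$ independent of $n$. Letting $n\to\infty$ gives $\gamma\geq0$.

(3) If $\overline M$ is constant, the graded pieces of the $p$-adic filtration of $\overline N/\varphi(\overline N)$ are trivial bundles, so $\gamma=0$.

Conversely, suppose $\gamma=0$. Let $\mathcal G$ be a quotient bundle of $\overline N/p\overline N$, and let $P$ be the kernel of $\varphi^n(\overline N)\to\varphi^{n*}\mathcal G$. Then
\[
p^n\deg\mathcal G=\deg(\overline N/P)\geq-c(bn+1)
\]
for all $n$, so $\deg\mathcal G\geq0$. Also $\overline N/p\overline N$ has degree zero, since $\det E$ does. So it comes from a strongly semistable bundle of degree zero on a curve over a finite field. Such a bundle becomes trivial on a finite cover \cite{LS}, hence on $\cZ$. We have $H^1(\cZ,\O)=0$, because every class on a curve is killed by Frobenius and Artin-Schreier covers. So a basis of $\overline N/p\overline N$ lifts successively to a basis of $\overline N$. In this basis Frobenius has entries in $H^0(\cZ,\cW)=W(\overline k)$.
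\end{proof}

\section{Heights of motives}\label{sec5}

In this section we apply the local results at all finite places of a number field $F$.

\subsection{Kato's heights are Arakelov heights}
We recall the definition from \cite[\S\S 1.3, 1.4]{Ka}. Let $M=H^w(Y)$ for a smooth projective variety $Y$ over $F$, with the lattice given by \'etale cohomology modulo torsion. Put $E=H^w_\dR(Y)$ and
\[
L_i=\det\gr^iE\otimes(\det\gr^{w-i}E)^{-1},\qquad L_\star=\bigotimes_iL_i^{\otimes i}=\lambda^{\otimes2}\otimes(\det E)^{\otimes-w}.
\]
These lines carry the complex Hodge norms at infinite places and the Kato norms at finite places. With absolute values normalized for the product formula, Kato sets
\[
H_i(M)=\prod_v|x|_v^{-1/2}\qquad(0\neq x\in L_i),
\]
and defines $H_\star$ in the same way from $L_\star$. Let $H_{\mathrm{Hdg}}$ be the variant of $H_\star$ which uses the Hodge norms at the finite places. We write $h_?=\log H_?/[F:\Q]$.

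\begin{thm}\label{heights}
Let $S$ be a smooth projective variety over $F$, let $f:Y\to S$ be smooth and projective, and put $M_s=H^w(Y_s)$. There is a projective flat model $\mathcal S$ of $S$ over $\O_F$, with hermitian $\Q$-line bundles $\overline\cL_?$ for $?\in\{0,\dots,w,\star,\mathrm{Hdg}\}$, such that
\[
h_?(M_s)=h_{\overline\cL_?}(s)\qquad\text{for all }s\in S(\overline F).
\]
The bundle $\overline\cL_{\mathrm{Hdg}}$ is nef on every fiber of $\mathcal S$ and has semipositive curvature. It differs from $\overline\cL_\star$ by a vertical $\Q$-divisor.
\end{thm}

\begin{proof}
Spread $f$ out to a smooth projective family over a smooth projective $\O_F[1/n]$-scheme, such that all Hodge cohomology sheaves are locally free and the Hodge-de Rham spectral sequence degenerates. Let $v\nmid n$ and $s\in S(\overline F_v)$. By \cite[\S 14]{BMS}, the BKF module of $M_s$ has as its reductions the integral de Rham cohomology and the crystalline cohomology of the fiber. So the Kato norms are those of the integral Hodge bundles; see \cite[1.3.6]{Ka}. By the theorem of Mazur and Ogus \cite[Theorem 8.26]{BO}, the elementary divisors of the crystalline Frobenius are given by the Hodge numbers. Lemma~\ref{saturated} then shows that the Hodge norms equal the Kato norms. In particular $H_{\mathrm{Hdg}}$ is well defined.

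Let $v\mid n$ lie above $p$. The local system $R^wf_*\Z_p$ modulo torsion is de Rham on $S_{F_v}^{\mathrm{an}}$, and its filtered bundle is relative de Rham cohomology \cite[Theorem 8.8]{Sch}. By Theorem~\ref{main}(1), our metrics at $v$ are piecewise linear. Fix a projective model over $\O_F$ extending the one over $\O_F[1/n]$, on which the line bundles extend. Each metric differs from that of the extension by a vertical $\Q$-Cartier divisor on an admissible blow-up. The center of the blow-up and the divisor are given by ideals containing a power of $p$, so they are defined over $\O_F$. Making these changes at all $v\mid n$, and using the complex Hodge metrics at infinity, gives $\mathcal S$ and the $\overline\cL_?$.

Classical points are dense, so $\overline\cL_{\mathrm{Hdg}}$ induces the Hodge metric at every finite place. It is nef on the closed fibers by Theorem~\ref{main}(2), hence also on the generic fiber. Its curvature is semipositive by \cite{Gr}, as the complex Hodge metric on $\det E$ is flat.
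\end{proof}

\subsection{Counting in a pencil}
Let $S\subset\mathbb P^1_\Q$ be a nonempty open subset and $Y\to S$ a smooth projective family. By \cite{KKMS}, after removing finitely many points from $S$, there is a finite map $g:S'\to\mathbb P^1_\Q$ from a smooth projective curve over which the family has a projective semistable model. Let $E$ be its logarithmic de Rham cohomology in degree $w$, and put
\[
\delta=\deg\lambda/\deg g .
\]
We have $\deg E=0$, and $\delta>0$ exactly when the period map is not constant \cite{Pe}.

\begin{thm}\label{count}
If $\delta>0$, then $\#\{s\in S(\Q):H_\star(M_s)\leq B\}\sim cB^{2/\delta}$ as $B\to\infty$, where $c>0$ is given by \eqref{constant} below.
\end{thm}

\begin{proof}
The bundle $E$ is the extension of the Gauss-Manin connection with nilpotent residues. So at every prime it is the bundle of \S\ref{setup}; see \cite[Theorem 1.1 and \S 4.1]{DLLZ2}. By Theorem~\ref{boundary}, the Kato metric on $L_\star$ is continuous on all of $S'$ at every prime.

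Spread out the semistable family over $\Z[1/n]$, so that its logarithmic Hodge cohomology is locally free and the Hodge-de Rham spectral sequence degenerates. For $p\nmid n$, the fiber over a point of $S'(\overline\Z_p)$ whose generic point is outside the boundary is \'etale locally smooth over $x_0\cdots x_j=a$ with $a\neq0$. By \cite[Theorems 7.4 and 8.7]{CK}, its lattice $M/\xi M$ is its logarithmic de Rham cohomology. So at these primes the Kato metric is the metric of the model.

The norm of $L_\star$ along $g$ is isomorphic to $\O(2\delta\deg g)$. It inherits continuous metrics at all primes, and these are standard at almost all primes. Over $S$ it is the $(\deg g)$-th power of $L_\star$, with its metrics. Hence for coprime integers $x,y$ with $(x:y)\in S$,
\[
H_\star(M_{(x:y)})^{1/\delta}=\rho_\infty(x,y)\,\rho_f(x,y).
\]
Here $\rho_f$ is a positive continuous function on the compact set $\Omega$ of primitive vectors in $\widehat\Z^2$. The function $\rho_\infty$ is homogeneous of degree one on $\mathbb R^2$, and is positive and continuous away from the finitely many lines given by the real points of $\mathbb P^1\setminus S$. At small angle $\alpha$ from one of these lines, Schmid's norm estimates \cite{Schmid} give
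\[
\rho_\infty(x,y)\gg|(x,y)|\cdot|\log\alpha|^{-\nu}
\]
for some $\nu\geq0$. It follows that the constant
\begin{equation}\label{constant}
c=\tfrac12\,\mathrm{vol}\{\rho_\infty\leq1\}\int_\Omega\rho_f^{-2}
\end{equation}
is finite and positive, where $\widehat\Z^2$ has measure one.

Put $\tau=B^{1/\delta}$. We must count, up to sign, the primitive vectors with $\rho_\infty\rho_f\leq\tau$. First consider those at angle at least $2^{-J}$ from the exceptional lines. If $\Omega'\subset\Omega$ is open and closed and $\Delta\subset\mathbb R^2$ is bounded and Jordan measurable, M\"obius inversion gives
\[
\#(\Z^2\cap\Omega'\cap\tau\Delta)\sim\mathrm{vol}(\Omega')\,\mathrm{vol}(\Delta)\,\tau^2.
\]
Bounding $\rho_f$ above and below by locally constant functions, we find that these vectors contribute $(c_J+o(1))\tau^2$, where $c_J\to c$ as $J\to\infty$.

A remaining vector lies at angle between $2^{-j-1}$ and $2^{-j}$ from an exceptional line, for some $j\geq J$, and has length at most $Q_j=O(\tau j^\nu)$. Non-proportional integer vectors of length at most $Q_j$ make an angle at least $Q_j^{-2}$. So there are $O(2^{-j}Q_j^2+1)$ such primitive vectors. The exceptional lines are algebraic, so by Liouville's inequality there are none unless $j=O(\log\tau)$. Their total number is therefore
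\[
O\Big(\tau^2\sum_{j\geq J}2^{-j}j^{2\nu}+\log\tau\Big).
\]
Let $\tau\to\infty$ and then $J\to\infty$.
\end{proof}

\end{document}
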